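\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hH}{\widehat H}
\newcommand{\Ln}[1]{\|#1\|_{L^2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sparse subspace embeddings in every dimension]{Optimal Conditioning for Sparse Subspace Embeddings\\ in Every Embedding Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

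\begin{abstract}
Let $S$ be an $m\times n$ sparse random sign matrix with about $s$ non-zeros per column, and let $U$ be a fixed $n\times d$ matrix with orthonormal columns. Chenakkod, Derezi\'nski, Dong and Rudelson (STOC 2024) proved that $SU$ has condition number $O(1/\theta)$ when $m=(1+\theta)d$ and $s=O(\log^4(d)/\theta^6)$. Heidary (2026) reached $s=O(\log d)$, settling the Nelson--Nguyen conjecture, when $m$ is a large multiple of $d$.

We show that for independent entries, $s=O(\log d)$ suffices for every $m\ge d$, with no dependence on $\theta$. The condition number of $SU$ is then $O(m/(m-d+1))$, even in the square case $m=d$. No oblivious embedding, sparse or dense, achieves a smaller order. If $s/\log d$ and $m-d$ both tend to infinity, at any rate, then the singular values of $SU$ lie between the Gaussian edges $1\pm\sqrt{d/m}$ up to a \emph{relative} error $o(1)$. For the OSNAP distribution we obtain $m=(1+\theta)d$ with $s=O(\log(d)/\theta^2)$.

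The proof reveals the rows of $S$ one at a time and follows a resolvent with a moving spectral parameter. The dependence on $\theta$ is removed by controlling the entrywise cube of this resolvent.
\end{abstract}

\maketitle

\section{Introduction}

Subspace embeddings, brought into numerical linear algebra by Sarl\'os \cite{Sar}, replace a tall matrix by a short sketch with comparable geometry. They underlie fast algorithms for regression, preconditioning and low-rank approximation.

\begin{definition}
A random $m\times n$ matrix $S$ is an \emph{oblivious subspace embedding} (OSE) for dimension $d$, with condition number $K$ and failure probability $\delta\in(0,1/3)$, if every $U\in\R^{n\times d}$ with $U^\top U=I$ satisfies
\[
\Pb\big(\kappa(SU)\le K\big)\ge1-\delta,\qquad\text{where }\kappa(SU)=s_{\max}(SU)/s_{\min}(SU).
\]
\end{definition}

After rescaling $S$, two-sided bounds on the singular values give the usual statement about distortion of norms. The benchmark is a Gaussian matrix, for which the extreme singular values of $SU$ are close to $1\pm\sqrt{d/m}$ \cite{BY}. For $m=(1+\theta)d$ with small $\theta$, its condition number is about $4/\theta$. For $m=d$ it is of order $d$.

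A matrix with only $s\ll m$ non-zeros per column is much cheaper to apply \cite{CW}. Nelson and Nguyen \cite{NN13} conjectured that $s=O(\log(d)/\varepsilon)$ and $m=O(d/\varepsilon^2)$ give distortion $1+\varepsilon$. Chenakkod, Derezi\'nski, Dong and Rudelson \cite{CDDR} obtained the conjectured dimension with polylogarithmic sparsity. Their main theorem goes further: it allows $m=(1+\theta)d$, with $\kappa=O(1/\theta)$ and $s=O(\log^4(d)/\theta^6)$. The sparsity was lowered in \cite{CDD1,CDD2}, and Heidary \cite{Hei} proved the conjecture. These later results take $m$ to be at least a large constant times $d$. This leaves the following question.

\medskip
\begin{center}
\emph{Does logarithmic sparsity match the Gaussian embedding for every $m\ge d$?}
\end{center}

\subsection{Main results}

We answer yes for the independent-entry model of \cite{CDDR}, denoted IID. Its entries equal $\pm1/\sqrt s$ with probability $s/(2m)$ each, and are zero otherwise. Throughout, $U$ is an arbitrary deterministic $n\times d$ matrix with $U^\top U=I$.

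\begin{theorem}[Sparse OSEs in every dimension]\label{t:main}
There is an absolute constant $C$, and for each $\delta\in(0,1/3)$ there are $s_\delta,c_\delta>0$, such that the following holds. If $m\ge d$ and $S$ is an $m\times n$ IID matrix with $C\log d+s_\delta\le s\le m/3$, then
\[
\Pb\Big(c_\delta\,\frac{m-d+1}{m}\le s_{\min}(SU)\le s_{\max}(SU)\le3\Big)\ge1-\delta .
\]
\end{theorem}

Thus $m=(1+\theta)d$ gives $\kappa=O(1/\theta)$, and $m=d$ gives $\kappa=O(d)$, with the same sparsity $O(\log d)$. One may also require that \emph{every} column have at most $2s$ non-zeros (Remark~\ref{r:cap}). With a few extra rows, we recover the Gaussian constants and allow small failure probabilities.

\begin{theorem}[Gaussian edges up to relative error]\label{t:sharp}
There is an absolute constant $C$ such that the following holds for $\eta\in(0,1)$ and $\delta\in(0,1/3)$. If $S$ is IID with
\[
C\eta^{-2}\log\frac d{\eta\delta}\le s\le \frac m3\qquad\text{and}\qquad m-d\ge C\eta^{-4}\log^2\frac1\delta,
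\]
then with probability at least $1-\delta$,
\[
(1-\eta)\big(1-\sqrt{d/m}\big)\le s_{\min}(SU)\le s_{\max}(SU)\le(1+\eta)\big(1+\sqrt{d/m}\big).
\]
\end{theorem}

The lower edge $1-\sqrt{d/m}$ may be as small as a constant multiple of $1/d$ here, so no additive estimate could replace this one. We also prove an additive estimate, because it covers the OSNAP distribution, which has exactly $s$ non-zeros per column.

\begin{theorem}[Fixed column sparsity; informal Theorem \ref{t:additive}]\label{t:osnap}
For $\theta\in(0,1)$, an OSNAP matrix with $m=(1+\theta)d$ rows and $s=O(\theta^{-2}\log(d/\delta))$ non-zeros per column is an OSE with condition number $O(1/\theta)$.
\end{theorem}

\begin{table}[ht]
\begin{tabular}{l||l|l|l|l}
Ref. & Model & Dimension $m$ & Sparsity $s$ & $\kappa(SU)$\\ \hline\hline
\cite{CDDR} & IID, OSNAP & $(1+\theta)d$ & $O(\log^4(d)/\theta^6)$ & $O(1/\theta)$\\
\cite{CDD1} & OSNAP & $Cd$ & $O(\log^3 d)$ & $O(1)$\\
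\cite{Hei} & OSNAP & $Cd$ & $O(\log d)$ & $O(1)$\\ \hline
Thm.~\ref{t:osnap} & OSNAP & $(1+\theta)d$ & $O(\log(d)/\theta^2)$ & $O(1/\theta)$\\
Thm.~\ref{t:main} & IID & any $m\ge d$ & $O(\log d)$ & $O(m/(m-d+1))$
\end{tabular}
\medskip
\caption{Sparse OSEs at constant failure probability. Here $C$ is a large constant.}
\end{table}

The orders in Theorem~\ref{t:main} cannot be improved. If $s\le\frac13\log d$, then with probability $1-o(1)$ one of the first $d$ columns of an IID matrix is zero. The next two elementary bounds apply to every distribution, by averaging over $S$.

\begin{theorem}[Lower bounds]\label{t:lower}
There is an absolute constant $c>0$ such that, for large $d$ and every deterministic $m\times n$ matrix $S$ with $d\le m\le2d$, the following hold.
\begin{enumerate}
\item If $n\ge4d$ and $U$ is uniformly random, then $\kappa(SU)\ge cd/(m-d+1)$ with probability at least $0.9$.
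\item If $m\le d+\sqrt d$, $n\ge d^3$ and $S$ has at most $\frac1{10}\log d$ non-zeros per column, then $S$ fails to be injective on at least $90\%$ of the $d$-dimensional coordinate subspaces.
\end{enumerate}
\end{theorem}

We do not prove Theorem~\ref{t:main} for OSNAP, whose rows are dependent, and we do not optimize $c_\delta$. For tall embeddings of small distortion, the dependence $s=O(\log(d)/\varepsilon)$ in \cite{Hei} remains better than ours.

\subsection{Overview of techniques}

Comparison with a Gaussian matrix locates the spectrum of $SU$ up to an additive error that is a power of $1/s$. It cannot see a gap of size $\theta$ below that scale. We instead reveal the rows one at a time.

Let $M_k$ be the Gram matrix of the first $k$ rows of $\sqrt m\,SU$. We follow $Q_k=\lambda_kU(M_k+\lambda_kI)^{-1}U^\top$, a smoothed projection onto the directions that these rows have nearly missed. The parameter $\lambda_k$ decreases linearly, so that $Q_k/\lambda_k$ is almost a martingale. A sparse row acts on $Q_k$ much as a Gaussian row would, provided that no diagonal entry of $Q_k$ is much larger than $\tr(Q_k)/d$.

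The main difficulty is to preserve this property. Each time $\tr Q_k$ halves, the obvious estimate adds $1/s$ to the variance of $\log(Q_k)_{jj}$. There are $\log(1/\theta)$ halvings, so this would lead to $s\gtrsim\log(d)\log(1/\theta)$. The obvious estimate is tight only if $Q_k$ has large blocks of strongly correlated coordinates. We rule these out by bounding the norm of the entrywise cube $Q_k^{\circ3}$. By the Schur product theorem, the cube decreases in the semidefinite order at each step. A one-sided martingale inequality therefore controls it using only fourth moments, and the variances above become a geometric series.

We stop when the number of remaining rows is of order $m-d$. These rows lift the small eigenvalues to the Gaussian edge, which we prove by letting them act on low-degree polynomials in their signs. When $m-d$ is bounded, we finish with the Berry--Esseen theorem instead.

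\subsection{Related work}

Earlier bounds for sparse OSEs use trace inequalities \cite{NN13,Coh} or matrix universality \cite{CDDR,CDD1,CDD2}. Tropp \cite{Tro26} and Tikhomirov \cite{Tik} studied the lower and upper edges separately. For injectivity alone with $m=Cd$, Beretta et al.\ \cite{Ber} showed that $s=O(\sqrt{\log d})$ suffices; they also divide the rows into two independent groups.

For $U=I$ and dense matrices, the order $(m-d+1)/m$ is due to Rudelson and Vershynin \cite{RV}. Sparse matrices of fixed aspect ratio are treated in \cite{GT,DZ}. For sparse square matrices, the order $1/d$ is known at polynomial sparsity \cite{CL}, while the bound of Basak and Rudelson \cite{BR} loses a factor $\exp(O(\log d/\log\log d))$ when $s\asymp\log d$. To our knowledge, Theorems~\ref{t:main} and~\ref{t:sharp} are new even for $U=I$.

Several of our tools are borrowed. Following a resolvent under rank-one updates comes from the barrier method \cite{BSS,SV,CT}, and moving the spectral parameter to produce a martingale is the method of characteristics \cite{vSW}. Row-by-row exposure of sparse matrices appears in \cite{SSS}. Splitting a random matrix into creation and annihilation operators is the basis of Heidary's proof \cite{Hei} and of the work of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW}. Lemma~\ref{l:fock} is a version of that idea. The new step is the resolvent estimate of Section~\ref{s:resolvent}.

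\section{Preliminaries}

\paragraph{\textit{Notation}}
The rows of $U$ are $u_1^\top,\dots,u_n^\top$, and $p=s/m$. The letters $C,c$ and the symbol $\lesssim$ refer to absolute constants. We write $\|\cdot\|$ for Euclidean and operator norms, $\preceq$ for the semidefinite order, and $\circ$ for the entrywise product. The Schur product theorem gives
\begin{equation}\label{e:schur}
0\preceq A\preceq A',\quad 0\preceq B\preceq B'\quad\Longrightarrow\quad 0\preceq A\circ B\preceq A'\circ B'.
\end{equation}
In particular, $\|A\circ B\|\le\|A\|\max_jB_{jj}$ for $A,B\succeq0$.

\medskip
\paragraph{\textit{Sparse embeddings}}
In the OSNAP model (OSNAP-IND-COL in \cite{CDDR}, SparseStack in \cite{Hei}), $s$ divides $m$ and each column is cut into $s$ equal blocks. Each block independently receives one entry $\pm1/\sqrt s$, with uniform position and sign. In both IID and OSNAP we can write $S_{ij}=\zeta_{ij}\sigma_{ij}/\sqrt s$. The $\sigma_{ij}$ are independent uniform signs, independent of $\zeta$. Within any one row, the $\zeta_{ij}$ are independent Bernoulli($p$) variables.

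\medskip
\paragraph{\textit{Concentration}}
Besides standard scalar inequalities, we use two results of Tropp. The first needs only a one-sided bound on the increments.

\begin{lemma}[Theorem 1.2 in \cite{Tro11}]\label{l:freedman}
Let $Y_k$ be symmetric $D\times D$ martingale differences with $\lambda_{\max}(Y_k)\le R$ and $\|\sum_k\E_{k-1}Y_k^2\|\le V$ almost surely. Then
\[
\Pb\Big(\max_k\lambda_{\max}\Big(\sum_{i\le k}Y_i\Big)\ge t\Big)\le D\exp\Big(-\frac{t^2}{2V+2Rt/3}\Big).
\]
\end{lemma}

\begin{lemma}[Theorems 7.2.1 and 7.7.1 in \cite{Tro15}]\label{l:intrinsic}
Let $Q\succeq0$ with $\|Q\|=1$, and let $X_j$ be independent symmetric matrices.
\begin{enumerate}
\item If $0\preceq X_j\preceq LI$ and $\sum_j\E X_j=Q$, then $\Pb(\|\sum_jX_j\|\ge x)\le2\tr(Q)(e/x)^{x/L}$ for $x\ge1+L$.
\item If $\E X_j=0$, $\|X_j\|\le R$ and $\sum_j\E X_j^2\preceq VQ$, then for $t\ge\sqrt V+R/3$ we have $\Pb(\|\sum_jX_j\|\ge t)\le8\tr(Q)\exp(-t^2/(2V+2Rt/3))$.
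\end{enumerate}
\end{lemma}

\section{Analysis by Low-degree Polynomials}\label{s:poly}

In this section we condition on the positions of the non-zeros and use only the signs. Let $\mathcal P_k$ be the space of $\R^d$-valued polynomials of degree at most $k$ in the signs, with $\Ln f^2=\E\|f\|^2$.

\subsection{Two lemmas on random signs}

\begin{lemma}[Creation and annihilation]\label{l:fock}
Let $Z=\sum_{i,j}\sigma_{ij}e_iw_{ij}^\top$ for deterministic $w_{ij}\in\R^d$. Put $C_i=\sum_jw_{ij}w_{ij}^\top$ and $\Sigma=\sum_iC_i$. Suppose $\tr C_i\le\beta^2$ and $\|C_i\|\le v^2$ for all $i$. Then multiplication by $Z$ is a sum $Z_++Z_-$ such that, for $f\in\mathcal P_k$,
\[
\Big|\Ln{Z_+f}^2-\Ln{\Sigma^{1/2}f}^2\Big|\le kv^2\Ln f^2,\qquad \Ln{Z_-f}^2\le(\beta^2+kv^2)\Ln f^2 .
\]
\end{lemma}

\begin{proof}
For a site $\alpha=(i,j)$, let $\partial_\alpha$ delete $\sigma_\alpha$ from the multilinear monomials that contain it, and send the other monomials to zero. Multiplication by $\sigma_\alpha$ is $\partial_\alpha^*+\partial_\alpha$, and $\sum_\alpha\Ln{\partial_\alpha f}^2\le k\Ln f^2$ on $\mathcal P_k$. Operators at different sites commute, and $\partial_\alpha\partial_\alpha^*=I-\partial_\alpha^*\partial_\alpha$. Hence, for any functions $f_\alpha$,
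\begin{equation}\label{e:ccr}
\Big\|\sum_\alpha\partial_\alpha^*f_\alpha\Big\|_{L^2}^2=\sum_\alpha\Ln{f_\alpha}^2+\sum_{\alpha\ne\alpha'}\langle\partial_{\alpha'}f_\alpha,\partial_\alpha f_{\alpha'}\rangle-\sum_\alpha\Ln{\partial_\alpha f_\alpha}^2 .
\end{equation}
Set $Z_+=\sum e_iw_{ij}^\top\partial_{ij}^*$ and $Z_-=\sum e_iw_{ij}^\top\partial_{ij}$.

Apply \eqref{e:ccr} to coordinate $i$ of $Z_+f$, with $f_{ij}=w_{ij}^\top f$. The first sum is $\Ln{C_i^{1/2}f}^2$. The other two together have absolute value at most
\[
\sum_{j,j'}\Ln{w_{ij}^\top\partial_{ij'}f}^2\le v^2\sum_{j'}\Ln{\partial_{ij'}f}^2 .
\]
Summing over $i$ proves the first bound.

For the second, let $F=(F_i)$ have degree at most $k$, and apply \eqref{e:ccr} to $Z_-^*F$, with $f_{ij}=w_{ij}F_i$. With $G_{ii'}=\sum_jw_{ij}\partial_{ij}F_{i'}$, we get
\[
\Ln{Z_-^*F}^2\le\beta^2\Ln F^2+\sum_{i,i'}\langle G_{ii'},G_{i'i}\rangle .
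\]
Since $\Ln{G_{ii'}}^2\le v^2\sum_j\Ln{\partial_{ij}F_{i'}}^2$, the last sum is at most $kv^2\Ln F^2$. As $Z_-$ does not raise degrees, duality completes the proof.
\end{proof}

\begin{lemma}[From polynomials to eigenvalues]\label{l:cheb}
Let $W$ be a symmetric $d\times d$ matrix whose entries have degree at most $2$ in the signs. Suppose $0\le\E\langle f,Wf\rangle\le K\Ln f^2$ for all $f\in\mathcal P_{2l}$. Fix $g>0$ and a deterministic $B\succeq0$. The probability that $W$ has a unit eigenvector $y$ with eigenvalue at most $-gK$ and with $y^\top By\ge1$ is at most $4\tr(B)(1+2\sqrt g)^{-2l}$.
\end{lemma}

\begin{proof}
The compression of $W$ to $\mathcal P_{2l}$ has spectrum in $[0,K]$. Its first $l$ powers agree with those of $W$ on constant vectors. Let $T=T_l(I-2W/K)$, where $T_l$ is the Chebyshev polynomial. Since $|T_l|\le1$ on $[-1,1]$, we get $\E\|Tx\|^2\le\|x\|^2$ for constant $x$, so $\E\tr(BT^2)\le\tr B$. On the event in question, $\tr(BT^2)\ge T_l(1+2g)^2\ge\frac14(1+2\sqrt g)^{2l}$. Apply Markov's inequality.
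\end{proof}

\subsection{Proof of Theorem \ref{t:osnap}}

The detailed statement follows. Theorem~\ref{t:osnap} is the case where $\varepsilon$ is a small multiple of $\theta$; note that $s\le m$ forces $\log(1/\theta)\lesssim\log(2d)$.

\begin{theorem}[Gaussian edges up to additive error]\label{t:additive}
Let $m\ge d$, $\varepsilon\in(0,1)$ and $\delta\in(0,1/3)$. If $S$ is IID or OSNAP with $C\varepsilon^{-2}\log(d/(\varepsilon\delta))\le s\le m$, then with probability at least $1-\delta$,
\[
1-\sqrt{d/m}-\varepsilon\le s_{\min}(SU)\le s_{\max}(SU)\le1+\sqrt{d/m}+\varepsilon .
\]
\end{theorem}

\begin{proof}
It suffices to obtain error $12\varepsilon$ for $\varepsilon\le1/32$. Put $y=\sqrt{d/m}$ and $\omega=y+\varepsilon$. Given $\zeta$, the matrix $Z=SU$ has the form in Lemma~\ref{l:fock}, with $w_{ij}=\zeta_{ij}u_j/\sqrt s$ and $v^2=1/s$. For OSNAP, $\Sigma=I$. For IID, Lemma~\ref{l:freedman} with $R=V=1/s$ gives $\|\Sigma-I\|\le\varepsilon$ with probability at least $1-\delta/4$.

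The variable $t_i=s\tr C_i=\sum_j\zeta_{ij}\|u_j\|^2$ has mean $sy^2$, and Bernstein's inequality gives $\Pb(t_i\ge s\omega^2)\le e^{-\varepsilon^2s}$. Forcing one $\zeta_{ij}$ to equal $1$ increases $t_i$ by at most $1$. Therefore
\[
\Pb(t_i\ge s\omega^2+1)\le\E\big[t_i\one_{t_i\ge s\omega^2+1}\big]\le pd\,e^{-\varepsilon^2s}.
\]
Summing over the rows gives $sd\,e^{-\varepsilon^2s}\le\delta/4$. Outside this event we may take $\beta=y+2\varepsilon$.

Fix such a $\zeta$, and let $l=\lfloor\varepsilon\omega s\rfloor$, so that $2lv^2\le2\varepsilon\omega\le4\varepsilon$. For $f\in\mathcal P_{2l}$ of norm one, Lemma~\ref{l:fock} gives $|\Ln{Z_+f}-1|\le5\varepsilon$ and $\Ln{Z_-f}\le y+3\varepsilon$. Thus $a_-\le\Ln{Zf}\le a_+$, where $a_\pm=\max\{0,1\pm(y+8\varepsilon)\}$ and $a_+^2-a_-^2\le32\omega$.

Apply Lemma~\ref{l:cheb} to $Z^\top Z-a_-^2I$ and to $a_+^2I-Z^\top Z$, with $B=I$, $K=32\omega$ and $g=\varepsilon^2/(32\omega^2)$. Since $l\sqrt g\gtrsim\varepsilon^2s$, with probability at least $1-\delta/2$ the spectrum of $Z^\top Z$ lies in $[a_-^2-\varepsilon^2/\omega,\ a_+^2+\varepsilon^2/\omega]$. So $s_{\max}(Z)\le a_++\varepsilon$. If $\omega\ge1/2$, then $s_{\min}(Z)\ge a_--\sqrt2\varepsilon$. Otherwise $a_-\ge1/4$, and $s_{\min}(Z)\ge a_--4\varepsilon$.
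\end{proof}

\section{Analysis of the Resolvent}\label{s:resolvent}

In this section and the next, $S$ is IID with $p\le1/3$. Let $\xi_1,\dots,\xi_m\in\R^n$ be the rows of $\sqrt m\,S$, and let $\xi$ denote a generic one. Put
\[
x_i=U^\top\xi_i,\qquad M_k=\sum_{i\le k}x_ix_i^\top,\qquad\text{so that}\qquad s_{\min}(SU)^2=\lambda_{\min}(M_m)/m .
\]
The coordinates of $\xi$ are independent and symmetric, with variance $1$ and fourth cumulant $\Lambda=1/p-3\in[0,1/p]$. Thus, for vectors $y_1,\dots,y_4$,
\begin{equation}\label{e:fourth}
\E\prod_{i=1}^4\langle y_i,\xi\rangle=\langle y_1,y_2\rangle\langle y_3,y_4\rangle+\langle y_1,y_3\rangle\langle y_2,y_4\rangle+\langle y_1,y_4\rangle\langle y_2,y_3\rangle+\Lambda\sum_j\prod_{i=1}^4(y_i)_j .
\end{equation}

\subsection{Quadratic forms in one row}

\begin{lemma}\label{l:row}
Let $0\preceq Q\preceq I$, $R\succeq0$, $\lambda,\lambda'\ge0$ and $b\ge2+\max_jQ_{jj}/p$. Put $Y=\lambda+\xi^\top Q\xi$ and $V=\lambda'+\xi^\top R\xi$, with means $\rho>0$ and $\nu$. Then:
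\begin{enumerate}
\item $\E[Y\xi\xi^\top]\preceq(\rho+b)I$.
\item $\Pb(Y\le\rho/2)\le e^{-\rho/(16b)}$.
\item $\E\big[V\int_0^{1/(2b)}e^{-tY}dt\big]\le\nu(1/\rho+16b/\rho^2)$.
\item If $\lambda'=\lambda>0$ and $R\preceq Q$, then
\[
\E\frac VY\le\frac\nu\rho+\frac{16b\nu}{\rho^2}+e^{-\rho/(4b)},\qquad\Var\frac VY\le\frac{16b\nu}{\rho^2}+e^{-\rho/(16b)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:fourth}, $\E[Y\xi\xi^\top]=\rho I+2Q+\Lambda\diag(Q)$, which gives (1). We next show that for $t\ge0$,
\begin{equation}\label{e:laplace}
\E e^{-tY}\le e^{-t\rho(1-bt)},\qquad\E\big[\xi\xi^\top e^{-tY}\big]\preceq\big(\E e^{-tY}\big)I .
\end{equation}
We may assume $\lambda=0$. Let $g$ be a standard Gaussian vector and $\gamma=\sqrt{2t}\,Q^{1/2}g$, so that $e^{-tY}=\E_ge^{i\langle\gamma,\xi\rangle}$. The characteristic function of $\xi$ is $\Phi(\gamma)=\prod_j\phi(\gamma_j)$, where $\phi(x)=1-p+p\cos(x/\sqrt p)>0$.

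We have $\Phi(\gamma)\le e^{-F(g)}$ with $F=p\sum_j(1-\cos(\gamma_j/\sqrt p))$. Since $\|Q\|\le1$ and $\sin^2\le2(1-\cos)$, we get $\|\nabla F\|^2\le4tF$. Let $\psi(u)=-\log\E e^{-uF}$. The Gaussian logarithmic Sobolev inequality, applied to $e^{-uF}$, gives $\psi-u\psi'\le2tu^2\psi'$. Hence $\psi(u)(1+2tu)/u$ is non-decreasing, and $\psi(1)\ge\E F/(1+2t)$. Moreover,
\[
\E F=p\sum_j\big(1-e^{-tQ_{jj}/p}\big)\ge t\rho\big(1-(b-2)t\big).
\]
This proves the first bound in \eqref{e:laplace} for $bt\le1$, and it is trivial otherwise.

For the second bound, write $y=1-\cos(x/\sqrt p)\ge0$. Because $p\le1/3$,
\[
-(\log\phi)''(x)=\frac{1-(1-p)y}{(1-py)^2}\le1 .
\]
So for any vector $v$,
\[
\E_\xi\langle v,\xi\rangle^2e^{i\langle\gamma,\xi\rangle}=-\partial_v^2\Phi=\Phi\cdot\big(-\partial_v^2\log\Phi-(\partial_v\log\Phi)^2\big)\le\|v\|^2\Phi .
\]
Averaging over $g$ completes the proof of \eqref{e:laplace}.

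Part (2) is Markov's inequality with $t=1/(4b)$. For $t\le1/(2b)$, \eqref{e:laplace} gives $\E Ve^{-tY}\le\nu(e^{-t\rho}+b\rho t^2e^{-t\rho/2})$, which integrates to (3).

In (4) we have $0\le V/Y\le1$, so $V/Y\le V\int_0^{1/(2b)}e^{-tY}dt+e^{-Y/(2b)}$. This bounds the mean. By \eqref{e:fourth}, $\Var V=2\tr R^2+\Lambda\sum_jR_{jj}^2\le b\nu$, and likewise $\Var Y\le b\rho$. On the event $Y>\rho/2$,
\[
\Big(\frac VY-\frac\nu\rho\Big)^2\le\frac{8(V-\nu)^2}{\rho^2}+\frac{8\nu^2(Y-\rho)^2}{\rho^4}.
\]
Together with (2) and $\nu\le\rho$, this bounds the variance.
\end{proof}

\subsection{Following the resolvent}

Given $a\in[1,d]$, put $k_*=\lfloor d-a\rfloor$. For $0\le k\le k_*$, define
\[
r_k=d+a-k,\qquad\pi_k=\frac{r_k}{r_0},\qquad\lambda_k=a\pi_k,\qquad Q_k=\lambda_kU(M_k+\lambda_kI)^{-1}U^\top .
\]
Then $I\succeq Q_0\succeq Q_1\succeq\dots\succeq0$ and $2a\le r_{k_*}<2a+1$.

\begin{proposition}\label{p:flow}
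There are absolute constants $\eta_0,C$ with the following property. Suppose $d\le m\le2d$, $0<\eta\le\eta_0$, $\delta\in(0,1/3)$, and
\[
C\eta^{-1}\log(1/\delta)\le a\le d,\qquad C\eta^{-1}\log(d/\delta)\le s\le m/3 .
\]
Then there is an event $\mathcal E$, determined by the first $k_*$ rows and of probability at least $1-\delta$, on which
\begin{equation}\label{e:flow}
\lambda_k+\tr Q_k\le r_k+\eta a,\qquad\max_j\,(Q_k)_{jj}\le p\,(1+16r_k/s)\qquad\text{for all }k\le k_* .
\end{equation}
Moreover, $\E\big[\one_{\mathcal E}\sum_j(Q_{k_*})_{jj}^2\big]\lesssim a^2/d$.
\end{proposition}

\begin{proof}
We choose a large constant $C_1$ and a small constant $\eta_0$, and then take $C$ large in terms of $C_1$. Implied constants depend on none of these.

Let $q=\lceil\log(3d/\delta)\rceil$. Let $k_0$ be the largest $k\le k_*$ with $r_k\ge C_1q$; it exists because $r_0\ge d\ge s$. Let $\tau$ be the first $k\le k_*$ at which one of the following conditions fails, with $\tau=\infty$ if there is none:
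\begin{align*}
\text{(A)}\quad&\rho_k:=\lambda_k+\tr Q_k\le r_k+\eta a;\\
\text{(B)}\quad&\max_j\,(Q_k)_{jj}\le8\pi_k,&&\text{required only for }k\le k_0;\\
\text{(C)}\quad&\|Q_k^{\circ3}\|\le\gamma_k:=C_1\big(\pi_k^{5/2}+\pi_k^2\,q/r_k\big),&&\text{required only for }k\le k_0 .
\end{align*}
All three hold at $k=0$. Set $\mathcal E=\{\tau=\infty\}$.

Since $m\le2d$, we have $\pi_k/p\le2r_k/s$. If $k_0<k_*$, then (B) at time $k_0$ and monotonicity give $\max_j(Q_k)_{jj}/p\le16(C_1q+1)/s\le1$ for all $k\ge k_0$. So \eqref{e:flow} holds at every time $k<\tau$. It remains to prove the moment bound, and to show that each condition fails at time $\tau$ with probability at most $\delta/3$. We will use
\begin{equation}\label{e:sums}
\sum_{k<k_*}\frac1{r_k}\le\log d,\qquad\sum_{i<k}r_i^{-1-\alpha}\le\frac{r_k^{-\alpha}}\alpha\quad(\alpha>0).
\end{equation}

\medskip\noindent\emph{1. One step of the process.}
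Fix $k<\min(\tau,k_*)$ and condition on the first $k$ rows. We omit the index $k$ where possible. Put $b=b_k=3+16r_k/s$ and
\[
\hQ=\lambda_{k+1}U(M_k+\lambda_{k+1}I)^{-1}U^\top .
\]
This matrix commutes with $Q$. Since $\lambda_{k+1}=(1-1/r)\lambda_k$, checking on eigenvalues gives
\begin{equation}\label{e:shift}
Q-\hQ=\frac1r\,Q(I-\hQ),\qquad\Big(1-\frac1r\Big)Q\preceq\hQ\preceq Q .
\end{equation}
With $\xi=\xi_{k+1}$, $z=\hQ\xi$ and $Y=\lambda_{k+1}+\xi^\top\hQ\xi$, the Sherman--Morrison formula reads
\[
Q_{k+1}=\hQ-zz^\top/Y .
\]
Lemma~\ref{l:row} applies to $Y$ with this $b$, and $\hat\rho:=\E Y\le\rho_k\le r+\eta a$.

We replace $1/Y$ by the bounded weight $w=\max\{0,\,2/r-Y/r^2\}\le\min\{1/Y,\,2/r\}$. Let $E=wzz^\top$ and $\bar E=\E E$. Then $0\preceq E\preceq\hQ$ and $Q_{k+1}\preceq\hQ-E$. Lemma~\ref{l:row}(1) gives
\[
\Big(\frac1r-\frac{\eta a+b}{r^2}\Big)\hQ^2\preceq\bar E\preceq\frac2r\,\hQ^2 .
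\]
By \eqref{e:shift}, $\hQ-\hQ^2/r=(1-1/r)Q+\hQ(Q-\hQ)/r\preceq(1-1/r+1/r^2)Q$. Therefore
\begin{equation}\label{e:drift}
0\preceq\hQ-\bar E\preceq\frac{\pi_{k+1}}{\pi_k}(1+2e_k)\,Q,\qquad e_k:=\frac{\eta a+b_k+1}{r_k^2}.
\end{equation}
By \eqref{e:sums}, $\sum_{k<k_*}e_k\le\eta/2+2/a+16\log(d)/s\le\eta$.

\medskip\noindent\emph{2. The trace.}
Let $V=\lambda_{k+1}+\xi^\top(\hQ-\hQ^2)\xi$, $\nu=\E V$ and $\Delta_k=V/Y\in[0,1]$. Taking traces above gives $\rho_{k+1}=\hat\rho-1+\Delta_k$, and \eqref{e:shift} gives $\rho_k-\hat\rho\ge\nu/r$. So $D_k=\rho_k-r_k$ satisfies
\[
D_0=0,\qquad D_{k+1}\le D_k+\Delta_k-\nu/r .
\]
The matrix $\hQ$ has at least $d-k=r-a$ eigenvalues equal to $1$. Hence $\hat\rho\ge r/2$ and $\nu\le\hat\rho-(r-a)\le2a$.

Put $\omega_k=ab_k/r_k^2+e^{-r_k/(32b_k)}$. Lemma~\ref{l:row}(4) gives $\Var\Delta_k\lesssim\omega_k$. If $D_k>0$, then $\hat\rho\ge(1-1/r)\rho_k\ge r-1$, and the same lemma gives $\E\Delta_k-\nu/r\lesssim\omega_k$. As $r_k/b_k\ge\min\{r_k/6,\,s/32\}$, we have
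\[
\Omega:=\sum_{k<k_*}\omega_k\lesssim1+a\log(d)/s .
\]
Consider the martingale with increments $\Delta_k-\E\Delta_k$, stopped at $\tau$. By Lemma~\ref{l:freedman}, with probability at least $1-\delta/3$ it stays $O(\Omega+\log(1/\delta))$ in absolute value. Given $k\le\min(\tau,k_*)$, sum the increments of $D$ from the last time $k'\le k$ with $D_{k'}\le0$. The first increment is at most $1$, and all later ones start from a positive value. Thus
\[
D_k\lesssim1+\Omega+\log(1/\delta)\lesssim\log(1/\delta)+a\log(d)/s .
\]
For large $C$ this gives $D_k\le\eta a$, so (A) does not fail.

\medskip\noindent\emph{3. The entrywise cube.}
Let $k<\min(\tau,k_0)$. Put $F=\hQ^{\circ2}$ and $\hH=\hQ^{\circ3}$, so that $\|F\|\le8\pi$ and $\|\hH\|\le\gamma$. Define
\[
J=\hH-(\hQ-E)^{\circ3},\qquad J_1=3F\circ E,\qquad J_2=3\hQ\circ E^{\circ2}.
\]
Since $J_1-J=J_2-E^{\circ3}$ and $0\preceq E\preceq\hQ$, \eqref{e:schur} gives
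\begin{equation}\label{e:J}
Q_{k+1}^{\circ3}\preceq\hH-J,\qquad J\succeq0,\qquad0\preceq J_1-J\preceq J_2\preceq3\gamma I .
\end{equation}
Let $G=\diag(\hQ^2)\preceq8\pi I$, and let $y_j$ be the columns of $\hQ$. By \eqref{e:fourth},
\begin{align}
\E\big[\hQ\circ(zz^\top)^{\circ2}\big]&=G\hQ G+2\,\hQ\circ(\hQ^2)^{\circ2}+\Lambda\,\hQ\circ F^2,\label{e:m1}\\
\E\big[(F\circ zz^\top)^2\big]&=\hQ^2\circ(FGF)+2(F\circ\hQ^2)^2+\Lambda\sum_j(F\circ y_jy_j^\top)^2.\label{e:m2}
\end{align}
We use $\hQ^2\preceq\hQ$ and $F^2\preceq8\pi F$. The three terms of \eqref{e:m1} then have norms at most $64\pi^2$, $2\gamma$ and $8\pi\gamma/p$. The first two terms of \eqref{e:m2} have norms at most $64\pi^2\gamma$ and $2\gamma^2$. For the third, $y_jy_j^\top\preceq\hQ_{jj}\hQ$ implies $\|F\circ y_jy_j^\top\|\le8\pi\gamma$, so
\[
\sum_j(F\circ y_jy_j^\top)^2\preceq8\pi\gamma\,F\circ\hQ^2\preceq8\pi\gamma^2I .
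\]
Now $w\le2/r$ and $2+8\pi/p\le b$. By \eqref{e:J}, $J^2\preceq2J_1^2+2(J_1-J)^2\preceq2J_1^2+6\gamma J_2$. We conclude that
\begin{equation}\label{e:Jmom}
\|\E J\|\lesssim\frac\gamma r,\qquad\|\E J_2\|\lesssim\frac{\pi^2+b\gamma}{r^2},\qquad\|\E J^2\|\lesssim\frac{\gamma(\pi^2+b\gamma)}{r^2}.
\end{equation}
Since $(3\hQ-\bar E)\circ\bar E^{\circ2}\succeq0$, we also have
\begin{equation}\label{e:Jmean}
\hH-\E J\preceq\hH-3F\circ\bar E+\E J_2\preceq(\hQ-\bar E)^{\circ3}+\E J_2 .
\end{equation}

Normalize by setting
\[
X_k=\frac{Q_k^{\circ3}}{\pi_k^3},\qquad B_k=\frac{\gamma_k}{\pi_k^3}=C_1\Big(\pi_k^{-1/2}+\frac q{\pi_kr_k}\Big),\qquad Y_k=\frac{\E J-J}{\pi_{k+1}^3},\qquad\mu=\frac1{C_1q}.
\]
Then $b_k/r_k\lesssim\mu$ and $1/(\pi_kr_k)\le\mu B_k$. Combining \eqref{e:drift}, \eqref{e:J}, \eqref{e:Jmom} and \eqref{e:Jmean} gives
\[
X_{k+1}\preceq X_k+Y_k+O\Big(e_k+\frac\mu{r_k}\Big)B_kI,\qquad\lambda_{\max}(Y_k)\lesssim\mu B_k,\qquad\|\E Y_k^2\|\lesssim\frac{\mu B_k^2}{r_k}.
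\]
The bound on $\lambda_{\max}(Y_k)$ uses $J\succeq0$; no upper bound on $J$ is needed. Set $Y_k=0$ for $k\ge\tau$.

For $i<k$ we have $B_i\le B_k(r_k/r_i)^{1/2}$. By \eqref{e:sums}, $\sum_{i<k}B_i/r_i\le2B_k$ and $\sum_{i<k}B_i^2/r_i\le B_k^2$. So the drift up to time $k$ is $O(\eta+\mu)B_k\le B_k/4$. Also $\|X_0\|\le1\le B_k/4$. If (C) fails at $\tau=k$, it follows that $\lambda_{\max}(\sum_{i<k}Y_i)\ge B_k/2$.

Each $Y_i$ has its range in the span of the vectors $y\circ y'\circ y''$ with $y,y',y''$ columns of $U$. This span has dimension at most $d^3$. Lemma~\ref{l:freedman} and a union bound over $k$ show that (C) fails with probability at most $d^4e^{-c/\mu}\le\delta/3$.

\medskip\noindent\emph{4. The diagonal.}
By \eqref{e:fourth}, $\E z_j^4\le3\hQ_{jj}^2+p^{-1}\sum_i\hQ_{ij}^4$. For $k<k_0$, the bound on the cube gives
\[
\sum_i\hQ_{ij}^4\le\Big(\sum_i\hQ_{ij}^2\Big)^{1/2}\Big(\sum_i\hQ_{ij}^6\Big)^{1/2}=(\hQ^2)_{jj}^{1/2}\,(\hH^2)_{jj}^{1/2}\le\gamma^{1/2}\,\hQ_{jj}^2 .
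\]
For $k\ge k_0$, we use $\hQ_{ij}^2\le\hQ_{ii}\hQ_{jj}\le p\,\hQ_{jj}$ to get $\sum_i\hQ_{ij}^4\le p\,\hQ_{jj}^2$. Thus $\E E_{jj}^2\le v_k\hQ_{jj}^2$, where $v_k=4r_k^{-2}(3+\gamma_k^{1/2}/p)$ for $k<k_0$ and $v_k=16r_k^{-2}$ for $k\ge k_0$. The sum of these variances has no logarithmic factor:
\[
\sum_{k<k_0}v_k\lesssim\frac1{C_1q}+\frac{\sqrt{C_1}}s\sum_{k<k_0}\frac{\pi_k^{1/4}+(q/r_k)^{1/2}}{r_k}\lesssim\frac1{C_1q}+\frac{\sqrt{C_1}}s .
\]
So $\sum_{k<k_0}v_k\le1/(2q)$ and $\sum_{k<k_*}v_k\lesssim1$.

Let $l\ge2$ be an integer. Taylor's formula on $0\le E_{jj}\le\hQ_{jj}$, followed by convexity of $x^l$, gives
\[
\E(Q_{k+1})_{jj}^l\le\hQ_{jj}^l-l\,\hQ_{jj}^{l-1}\bar E_{jj}+\tfrac12l^2v_k\hQ_{jj}^l\le(\hQ-\bar E)_{jj}^l+\tfrac12l^2v_kQ_{jj}^l .
\]
Put $\Psi_k=\sum_j((Q_k)_{jj}/\pi_k)^l$, so that $\Psi_0\le d$. When $r_k\ge4l$, \eqref{e:drift} yields
\[
\E\Psi_{k+1}\le\exp(2le_k+l^2v_k)\,\Psi_k .
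\]
Taking $l=q$ and $\eta_0\le1/4$, the unconditional expectation of $\Psi_{\min(\tau,k_0)}$ is at most $de^q$. Hence (B) fails at time $\tau$ with probability at most $d(e/8)^q\le\delta/3$. Taking $l=2$ gives $\E[\one_{\mathcal E}\Psi_{k_*}]\lesssim d$. Since $\pi_{k_*}\le3a/d$, this is the claimed moment bound.
\end{proof}

\section{Analysis of Nearly-square and Square Embeddings}

\subsection{Proof of Theorem \ref{t:sharp}}

The next lemma describes the effect of the remaining rows. In it, $Q$ is a deterministic $d\times d$ matrix.

\begin{lemma}\label{l:lift}
Let $\eta\in(0,1)$ and $\delta\in(0,1/3)$. Suppose $N\ge C\eta^{-4}\log^2(1/\delta)$ and $s\ge C\eta^{-2}\log(N/\delta)$. Let $0<\lambda\le N$, and let $Q$ be positive definite with
\[
\|Q\|=1,\qquad N/6\le\tr Q\le N,\qquad\max_ju_j^\top Qu_j/p\le L:=1+16N/s .
\]
Then with probability at least $1-\delta$,
\[
\lambda Q^{-1}+\sum_{i\le N}x_ix_i^\top\succeq\big(1-O(\eta)\big)\frac{\lambda N}{\lambda+\tr Q}\,I .
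\]
\end{lemma}

\begin{proof}
Put $\ell=\log(N/\delta)$ and $v^2=16L+3N^{1/4}$. Since $\ell\lesssim N^{1/4}\log(1/\delta)$, the hypotheses give
\begin{equation}\label{e:small}
v^2\ell\le c_0\eta^2N,
\end{equation}
where $c_0$ is as small as we like if $C$ is large. Let $w_{ij}=\zeta_{ij}Q^{1/2}u_j/\sqrt p$ and $C_i=\sum_jw_{ij}w_{ij}^\top$. Then $\|w_{ij}\|^2\le L$, $\E C_i=Q$ and $\E C_i^2\preceq(1+L)Q$.

Call row $i$ good if $\|C_i\|\le v^2$ and $\tr C_i\le\beta^2:=\tr Q+\eta N$. By Lemma~\ref{l:intrinsic}(1), the first condition fails with probability at most $2N\cdot N^{-4}$. By Bernstein's inequality and \eqref{e:small}, the second fails with probability at most $N^{-3}$. The Cauchy--Schwarz inequality then gives
\[
\big\|\E[C_i\one_{i\text{ not good}}]\big\|\le\big(3N^{-3}(1+L)\big)^{1/2}\le\eta .
\]
Let $\Sigma$ be the sum of $C_i$ over the good rows. Lemma~\ref{l:intrinsic}(2), with $R=v^2$ and $V=N(1+L)$, shows that $\|\Sigma-NQ\|\le2\eta N$ with probability at least $1-\delta/2$. Fix such a $\zeta$. Let $Z$ have rows $x_i^\top Q^{1/2}$ for the good indices $i$.

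Take $l=\lceil C'\ell/\eta\rceil$ for a large constant $C'$, chosen before $c_0$, so that $2lv^2\le\eta N$. Put
\[
t=\min\{\tr(Q)/\lambda,\ 1/\eta\}\ge1/6,\qquad A=(1+1/t)(\tr Q+2\eta N)+\eta N .
\]
For $f\in\mathcal P_{2l}$, Lemma~\ref{l:fock} and the identity $Z_+=Z-Z_-$ give
\[
\Ln{\Sigma^{1/2}f}^2\le(1+t)\Ln{Zf}^2+A\Ln f^2,\qquad\Ln{Zf}^2\lesssim N\Ln f^2 .
\]
So $W=(1+t)Z^\top Z+AI-\Sigma$ satisfies the hypothesis of Lemma~\ref{l:cheb}, with $K$ a constant multiple of $N/\eta$.

A unit eigenvector $y$ of $W$ with negative eigenvalue has $y^\top\Sigma y\ge A\ge\beta^2$. We may therefore use $B=\Sigma/\beta^2$, whose trace is at most $N$. With $g=\eta N/K\gtrsim\eta^2$, the lemma gives $W\succeq-\eta NI$, except with probability $4N(1+c\eta)^{-2l}\le\delta/2$.

Since $\tr(Q)/t\le\lambda+\eta\tr Q$ and $1+t\le(\lambda+\tr Q)/\lambda$, we obtain
\[
NQ\preceq(1+t)Z^\top Z+(A+3\eta N)I\preceq\big(1+O(\eta)\big)\frac{\lambda+\tr Q}\lambda\,\big(Z^\top Z+\lambda I\big).
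\]
Conjugate by $Q^{-1/2}$ and add back the discarded rows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Theorem~\ref{t:additive} gives the upper bound. It also gives the lower bound when $m\ge2d$. So let $h=m-d\le d$. It suffices to obtain relative error $O(\eta)$ and failure probability $2\delta$ for small $\eta$.

Apply Proposition~\ref{p:flow} with
\[
a=\sqrt{md}-d\in[h/3,\,h/2],
\]
and condition on the first $k_*$ rows, on the event $\mathcal E$. Write $r=r_{k_*}$, $\lambda=\lambda_{k_*}$ and $Q=\lambda(M_{k_*}+\lambda I)^{-1}$. There remain $N=m-k_*=r+h-a$ rows, and $h\le N\le2h$.

The matrix $Q$ has at least $d-k_*\ge a\ge N/6$ eigenvalues equal to $1$. Also $\lambda+\tr Q\le r+\eta a\le N$. Together with \eqref{e:flow}, this verifies the hypotheses of Lemma~\ref{l:lift}. Hence, with conditional probability at least $1-\delta$,
\[
M_m+\lambda I\succeq\big(1-O(\eta)\big)\frac{\lambda N}r\,I .
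\]
Now $N-r=h-a\ge N/4$ and $\lambda/r=a/(d+a)$. Therefore
\[
\lambda_{\min}(M_m)\ge\big(1-O(\eta)\big)\frac{a(h-a)}{d+a}=\big(1-O(\eta)\big)\big(\sqrt m-\sqrt d\big)^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

The upper bound follows from Theorem~\ref{t:additive}. It suffices to prove the lower bound with failure probability $O(\delta)$. If $m-d\ge h_\delta:=C\log^2(1/\delta)$, apply Theorem~\ref{t:sharp} with $\eta=1/2$, and use $1-\sqrt{d/m}\ge(m-d)/(2m)$.

Now suppose $m-d<h_\delta$. Since $m\ge3s_\delta$, we may assume that $d$ is large in terms of $\delta$ and that $m\le2d$. We use only the first $d$ rows, and show that $\tr M_d^{-1}\le C_\delta d$. This gives $s_{\min}(SU)\ge(C_\delta dm)^{-1/2}$, as required.

Apply Proposition~\ref{p:flow} with $\eta=\eta_0$ and a large integer $a$ depending only on $\delta$. Let $\Pi_k$ be the orthogonal projection onto $\ker M_k$, and let $M_k^+$ be the pseudoinverse. Put
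\[
P_k=U\Pi_kU^\top,\qquad Y_k=\|\Pi_kx_{k+1}\|^2,\qquad T_k=1+\tr M_k^+ .
\]
For $k\le k_*$ we have $P_k\preceq Q_k$. If $x_1,\dots,x_{k+1}$ are linearly independent, block inversion of their $(k+1)\times(k+1)$ Gram matrix gives
\begin{equation}\label{e:T}
T_{k+1}=T_k+\frac{1+x_{k+1}^\top M_k^+x_{k+1}}{Y_k}.
\end{equation}

\medskip\noindent\emph{1. The first $k_*=d-a$ rows.}
Let $\mathcal G_k$ be the event that, for all $i<k$, we have $\max_j(P_i)_{jj}\le p(1+16r_i/s)$ and $Y_i\ge(d-i)/2$. On $\mathcal G_k$ the matrix $M_k$ has rank $k$, so $\rho:=\tr P_k=d-k\ge r_k/2$. Whenever the diagonal bound holds at time $k$, Lemma~\ref{l:row} applies to $Y_k$ with $b=3+32\rho/s$. By its part (2),
\[
\Pb(\mathcal E\setminus\mathcal G_{k_*})\le\sum_{\rho>a}e^{-\rho/96}+de^{-s/1024}\le\delta .
\]
On the event $Y_k\ge\rho/2$, we have $1/Y_k\le(1+4b/\rho)\int_0^{1/(2b)}e^{-tY_k}dt$. The numerator in \eqref{e:T} has conditional mean $T_k$, and $b\le\rho$. So Lemma~\ref{l:row}(3) gives
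\[
\E\big[T_{k+1}\one_{\mathcal G_{k+1}}\big]\le\Big(1+\frac1\rho+O\Big(\frac b{\rho^2}\Big)\Big)\E\big[T_k\one_{\mathcal G_k}\big].
\]
The product of these factors over $a<\rho\le d$ is $O(d)$, because $\sum_\rho b/\rho^2\lesssim1+\log(d)/s\lesssim1$. By Markov's inequality and Proposition~\ref{p:flow}, outside an event of probability $O(\delta)$, the matrix $M_{k_*}$ has rank $k_*$ and
\[
T_{k_*}\lesssim\frac d\delta,\qquad\sum_j(P_{k_*})_{jj}^2\lesssim\frac{a^2}{d\delta}.
\]

\medskip\noindent\emph{2. The last $a$ rows.}
For $k_*\le k<d$, condition on the first $k$ rows and pick a unit vector $y\in\ker M_k$. Then $\langle u_j,y\rangle^2\le(P_{k_*})_{jj}$. The variable $\langle x_{k+1},y\rangle$ is a sum of independent centered terms of total variance one. The sum of their third absolute moments is
\[
p^{-1/2}\sum_j|\langle u_j,y\rangle|^3\le\Big(p^{-1}\sum_j\langle u_j,y\rangle^4\Big)^{1/2}\lesssim\frac a{\sqrt{s\delta}}.
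\]
If $s_\delta$ is large, the Berry--Esseen theorem gives $Y_k\ge\langle x_{k+1},y\rangle^2\ge(\delta/a)^2$, except with probability $2\delta/a$. The numerator in \eqref{e:T} is at most $(a/\delta)T_k$, except with probability $\delta/a$. So with probability at least $1-3\delta$, all $a$ steps increase the rank, and
\[
T_d\le\big(1+(a/\delta)^3\big)^a\,T_{k_*}\le C_\delta d .
\]
This proves Theorem~\ref{t:main}.\qed

\begin{remark}[Worst-case column sparsity]\label{r:cap}
Obtain $S'$ from $S$ by setting to zero every column with more than $2s$ non-zeros. If $D$ is binomial with parameters $m$ and $p$, then by symmetry of the signs,
\[
\E\|(S-S')U\|_F^2=d\,\E\big[(D/s)\one_{D>2s}\big]\le d\,\Pb(D>2s-1)\le de^{-cs}.
\]
After increasing $C$ and $s_\delta$, we get $\|(S-S')U\|\le c_\delta/(2d)$ with probability at least $1-\delta$. Since $(m-d+1)/m\ge1/d$, Theorem~\ref{t:main} also holds for $S'$, with adjusted constants.
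\end{remark}

\section{Analysis of Lower Bounds}

\begin{proof}[Proof of Theorem \ref{t:lower}]
(1) Write $U=G(G^\top G)^{-1/2}$, where $G$ is an $n\times d$ standard Gaussian matrix. Then $\kappa(SU)\ge\kappa(SG)/\kappa(G)$, and $\kappa(G)\le4$ with probability $1-o(1)$. By rotation invariance, $SG$ has the singular values of $DG'$. Here $D$ is the $m\times m$ diagonal matrix of singular values of $S$, in decreasing order, and $G'$ is an $m\times d$ standard Gaussian matrix. Hence
\[
\kappa(SG)\ge\|e_1^\top G'\|/s_{\min}(G').
\]
The numerator is at least $\sqrt d/2$ with probability $1-o(1)$.

Let $h=m-d$, and regress the first column of $G'$ on the others, with coefficient vector $\beta$. The squared residual has law $\chi^2_{h+1}$. By the standard formula for quadratic forms in an inverse Wishart matrix, $\|\beta\|^2$ is distributed as a ratio $\chi^2_{d-1}/\chi^2_{h+2}$. Testing $G'$ on the vector $(1,-\beta)$ gives $s_{\min}(G')^2\lesssim(h+1)^2/d$ with probability at least $0.95$. This proves (1).

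(2) Put $s=\frac1{10}\log d$, and sample $d$ columns of $S$ independently and uniformly. They are distinct with probability at least $1-1/d$. At least half of the rows of $S$ have a fraction at most $2s/d$ of non-zero entries. Each such row vanishes on the sample with probability at least $(1-2s/d)^d\ge d^{-0.3}$. So the expected number of vanishing rows is at least $d^{0.7}/2$.

Changing one sampled column changes this number by at most $s$. By the bounded differences inequality, it exceeds $\sqrt d\ge m-d$ with probability $1-o(1)$. The sampled columns then have rank less than $d$.
\end{proof}

\end{document}
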